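\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{On the discrete spectrum of $\Sp_{2n_1}\times\Sp_{2n_2}\bs\Sp_{2n_1+2n_2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the discrete series of the $p$-adic symmetric space
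$\Sp_{2n_1}\times\Sp_{2n_2}\bs\Sp_{2n_1+2n_2}$ for all $n_1$ and $n_2$,
by taking derivatives of invariant functionals.
As an application, we decompose its $L^2$-space,
which proves the conjecture of Sakellaridis--Venkatesh on the unitary spectrum for this family.
\end{abstract}

\tableofcontents

\section{Introduction}
Harmonic analysis on a symmetric space is built from its \textit{discrete series}.
Let $V=V_1\oplus V_2$ be an orthogonal sum of symplectic spaces over a $p$-adic field $F$,
with $\dim V_i=2n_i$. Put
\[
G=\Sp(V),\qquad H=\Sp(V_1)\times\Sp(V_2),\qquad X=H\bs G.
\]
We write $n=n_1+n_2$, $n_2=a$ and $n_1=a+t$, and we may assume that $t\geq0$.

\begin{defi}\label{def}
\begin{enumerate}
\item
Let $\Phi(a)$ be the set of tempered $L$-parameters
$\phi\colon W_F\times\SL_2(\C)\to\Sp_{2a}(\C)$.
We call $\phi$ \textbf{discrete} if it is a multiplicity-free sum of irreducible symplectic representations.
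\item
Let $\tau_\phi$ be the tempered representation of $\GL_{2a}(F)$ with parameter $\phi\in\Phi(a)$.
We denote by $\pi(\phi,t)$ the Langlands quotient of
\[
|\cdot|^{t}\times|\cdot|^{t-1}\times\dots\times|\cdot|^{1}\times\tau_\phi|\cdot|^{1/2}\rtimes\one .
\]
\end{enumerate}
\end{defi}

The representation $\pi(\phi,t)$ of $G$ lies in the $A$-packet of
\[
\psi(\phi,t)=(\phi\boxtimes S_2)\oplus(\one\boxtimes S_{2t+1}).
\]
Sakellaridis--Venkatesh \cite[Conjecture 16.2.2]{SV} conjectured that $L^2(X)$ is a direct integral
over $\phi\in\Phi(a)$, for the natural class of measures,
whose fiber at $\phi$ is a sum of members of this $A$-packet.
The closest earlier results are the following:
\begin{itemize}
\item
the reduction of $L^2(X)$ to the discrete series of $X$ and of its boundary degenerations,
by Sakellaridis--Venkatesh \cite{SV} and Delorme \cite{D};
\item
the case $n_1=n_2=1$, where $X$ is a quadric, by Gan--Gomez \cite{GG};
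\item
the analogous conjecture for $\Sp_{2k}\bs\GL_{2k}$, by Lapid--Offen \cite{LO2};
\item
the existence of $H$-invariant functionals on $\pi(\phi,0)$,
by Ginzburg--Rallis--Soudry \cite{GRS} for supercuspidal $\tau_\phi$, and by Lapid--Mao \cite{LM} in general.
\end{itemize}
For $t=0$, the automorphic counterpart is studied in \cite{LO1},
and the relation with generalized Shalika models in \cite{Ha, Li}.
As far as we know, the discrete series of $X$ have not been classified beyond small rank.
\vskip 10pt

In this paper, we show that they are exactly the representations $\pi(\phi,t)$ with $\phi$ discrete,
each with multiplicity one (Theorem \ref{main}).
We deduce that
\[
L^2(X)\cong\int^{\oplus}_{\Phi(a)}\pi(\phi,t)\,d\mu(\phi)
\]
(Corollary \ref{planch}). This proves the conjecture for $X$ and identifies the member of each packet that occurs.
We determine the class of the measure $\mu$, but we do not compute the Plancherel density.
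\vskip 10pt

The idea comes from Atobe's paper \cite{At} on derivatives.
There, a representation is differentiated along a segment, one supercuspidal factor at a time,
and both its temperedness and its Langlands data are read off from the exponents removed
(\cite[Corollary 2.12, Theorem 2.13]{At}).
Moreover, the representations $L(\Delta_\rho[x-1,-x]^b;T)$ are placed in $A$-packets with a factor $S_2$,
so that a lemma of Xu controls their derivatives.
We apply the same process to a representation together with an invariant functional.
The functional forces the derivatives to come in pairs $(\rho|\cdot|^x,\rho|\cdot|^{x+1})$,
except at three values of $x$, and each pair produces a constant term on $X$ (Proposition \ref{step}).
Summing along a segment shows that the Langlands data of a discrete series
cannot be further from tempered than those of $\pi(\phi,t)$.
The opposite bound holds for every distinguished representation (Proposition \ref{siegel}).
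It comes from a local form of the Fourier expansions of Ash--Ginzburg--Rallis \cite{AGR}.
\vskip 10pt

The sections are arranged in the following way.
In \S\ref{s.rep}, we collect what we need on induced representations, derivatives and $A$-packets.
In \S\ref{s.fun}, we study invariant functionals and prove the two bounds.
The main results and some examples are in \S\ref{s.main}.
Theorem \ref{main} is proved in \S\ref{s.proof}.

\subsection*{Notation}
The field $F$ is a finite extension of $\mathbb{Q}_p$, and $p$ is arbitrary.
We write $\GL_m=\GL_m(F)$, and $S_b$ for the irreducible algebraic representation of $\SL_2(\C)$ of dimension $b$.
Representations are smooth and of finite length, unless we say otherwise.
Parabolic induction and Jacquet modules are normalized.
The letter $\rho$ denotes an irreducible unitary supercuspidal representation of some $\GL_d$.
If $\lambda$ is an irreducible representation of $\GL_m$ with central character $\omega$,
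we define $e(\lambda)\in\R$ by $|\omega(z)|=|z|^{e(\lambda)}$.
Thus $e(\rho|\cdot|^x)=dx$.

\section{Representations of classical groups}\label{s.rep}

\subsection{Representations of $\GL_m$}
A \textbf{letter} is a representation $\rho|\cdot|^x$ with $x\in\R$.
The \textbf{words} of a representation are the sequences of letters occurring in its supercuspidal Jacquet modules.
The words of $\lambda_1\times\lambda_2$ are the shuffles of those of $\lambda_1$ and $\lambda_2$.
For $x-y\in\mathbb{Z}_{\geq0}$, let $\Delta_\rho[x,y]$ be the socle of
$\rho|\cdot|^x\times\rho|\cdot|^{x-1}\times\dots\times\rho|\cdot|^y$.
It has a single word, which we abbreviate to $(x,x-1,\dots,y)$.
For a unitary discrete series $\delta$, the Speh representation $S(\delta)$ is the socle of
$\delta|\cdot|^{-1/2}\times\delta|\cdot|^{1/2}$.

\begin{thm}\label{GL}
\begin{enumerate}
\item
{\rm(\cite{HR})}
The space of $\Sp_{2k}$-invariant functionals on an irreducible representation of $\GL_{2k}$
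has dimension at most one. It is zero for generic representations if $k\geq1$.
\item
{\rm(\cite{LO2})}
The discrete series of $\Sp_{2k}\bs\GL_{2k}$, modulo the center, are the representations $S(\delta)$.
\item
{\rm(\cite[Theorem 3.1]{M1})}
Let $m_1,m_2\geq1$. If a supercuspidal representation has a nonzero functional
transforming by a positive character of $\GL_{m_1}\times\GL_{m_2}$, then $m_1=m_2$.
\item
{\rm(\cite{JR, M2, M3})}
The space of $\GL_a\times\GL_a$-invariant functionals on an irreducible tempered representation of $\GL_{2a}$
has dimension one if its parameter is symplectic, and is zero otherwise.
\end{enumerate}
\end{thm}

\subsection{Representations of $\Sp(V)$}\label{Sp}
Let $P_m$ be the stabilizer of an isotropic subspace $E$ of dimension $m$.
Every irreducible representation of $G$ is the unique irreducible quotient of a standard module
\begin{equation}\label{std}
\Delta_1^\vee\times\dots\times\Delta_s^\vee\rtimes T,
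\end{equation}
where $T$ is tempered and $\Delta_i=\Delta_{\rho_i}[x_i,y_i]$ with $x_1+y_1\leq\dots\leq x_s+y_s<0$.
As in \cite{At}, it is denoted by $L(\Delta_1,\dots,\Delta_s;T)$.

Let $\lambda$ be a representation of $\GL_n$.
We view $\lambda^\vee\rtimes\one$ as a space of sections over the variety of Lagrangians $Y\subset V$.
The strata $\dim(Y\cap E)=p$ give a filtration of $\Jac_{P_m}(\lambda^\vee\rtimes\one)$.
Put $q=m-p$. By the geometric lemma (see \cite{T}), the constituents of the \textbf{$(p,q)$-piece} are those of
\begin{equation}\label{piece}
(\mu_1\times\mu_3^\vee)\boxtimes(\mu_2\rtimes\one),
\end{equation}
where $\mu_1\boxtimes\mu_2\boxtimes\mu_3$ runs over the constituents of
the Jacquet module of $\lambda^\vee$ of type $(p,n-m,q)$.
So a word of $\mu_1$ is the beginning of a word of $\lambda^\vee$,
and a word of $\mu_3^\vee$ is the beginning of a word of $\lambda$.

For $\phi\in\Phi(a)$, let $Z_t$ be the character $|\det|^{-(t+1)/2}$ of $\GL_t$.
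Its word is $(-t,\dots,-1)$. Set
\[
\lambda(\phi,t)=Z_t\times\tau_\phi|\cdot|^{-1/2},\qquad J(\phi,t)=\lambda(\phi,t)^\vee\rtimes\one .
\]
Then $J(\phi,t)$ is a quotient of the standard module in Definition \ref{def},
so its unique irreducible quotient is $\pi(\phi,t)$.
No segment of $\tau_\phi|\cdot|^{-1/2}$ is juxtaposed to that of $Z_t$,
so $\lambda(\phi,t)$ is irreducible by \cite{BLM}.
Note that $e(\lambda(\phi,t))=-(n+t^2)/2$.

The \textbf{Siegel exponents} of a representation $\Pi$ of $G$ are the numbers $e(\mu)$,
where $\mu$ is a constituent of $\Jac_{P_n}(\Pi)$.

\begin{lem}\label{low}
\begin{enumerate}
\item
The Siegel exponents of \eqref{std} are at least $\sum_ie(\Delta_i)$.
\item
The Siegel exponents of the kernel of $J(\phi,t)\to\pi(\phi,t)$ are greater than $-(n+t^2)/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\lambda=\Delta_1\times\dots\times\Delta_s$ in (1) and $\lambda=\lambda(\phi,t)$ in (2).
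A term $\mu_1\times\mu_3^\vee$ has exponent $e(\lambda)+2e(\mu_1)$.
Every nonempty beginning of a word of $\lambda^\vee$ has positive exponent,
so $e(\mu_1)>0$ unless $p=0$.
The contribution of $T$ is non-negative by Casselman's criterion. This gives (1).
In (2), the term with $p=0$ is the irreducible representation $\lambda$,
and it occurs in $\Jac_{P_n}(\pi(\phi,t))$ by second adjointness.
\end{proof}

\subsection{Derivatives}
For a representation $\sigma$ of a symplectic group, we define its \textbf{derivative} by
\[
D_{\rho|\cdot|^x}(\sigma)=\bigl(\Jac_{P_d}(\sigma)\otimes(\rho|\cdot|^x)^\vee\bigr)_{\GL_d}.
\]
Its constituents occur in the partial Jacquet module $\Jac_{\rho|\cdot|^x}(\sigma)$ of \cite{At}.
If $\rho|\cdot|^x$ is the first letter of neither $\Delta$ nor $\Delta^\vee$,
only one term of the geometric lemma contributes, and
\begin{equation}\label{leib}
D_{\rho|\cdot|^x}(\Delta^\vee\rtimes\sigma)\cong\Delta^\vee\rtimes D_{\rho|\cdot|^x}(\sigma).
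\end{equation}

\subsection{Arthur packets}
The $L$-packet attached to $\psi(\phi,t)$ is $\{\pi(\phi,t)\}$.
It is contained in the $A$-packet $\Pi_{\psi(\phi,t)}$ by \cite[Proposition 7.4.1]{Ar}.
Arthur's theory is needed only for this interpretation and for Corollary \ref{cusp},
where we use the following lemma in the way of \cite[Example 3.5]{At}.

\begin{lem}[Xu {\cite[Proposition 8.3]{X}}]\label{xu}
Let $\psi=\bigoplus_i\rho_i\boxtimes S_{a_i}\boxtimes S_{b_i}$ be of good parity, and let $\pi\in\Pi_\psi$.
If $\Jac_{\rho|\cdot|^x}(\pi)\neq0$, then $\rho\cong\rho_i$ and $x=(a_i-b_i)/2$ for some $i$.
\end{lem}

\section{Invariant functionals}\label{s.fun}
In this section, $t=n_1-n_2$ may have either sign.
An \textbf{invariant functional} is an $H$-invariant linear form $\ell$ on a representation $\Pi$ of $G$.
Its \textbf{coefficients} are the functions $Hg\mapsto\ell(gv)$ on $X$.
We use the same terms for smaller pairs $(G,H)$, and call $t$ the \textbf{defect} of the pair.
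Let $\theta\in H$ be $1$ on $V_1$ and $-1$ on $V_2$.

\subsection{Exponents}
For $1\leq j\leq\min\{n_1,n_2\}$, choose an isotropic subspace $E_j$ of dimension $2j$
which is in perfect duality with $\theta E_j$. It is unique up to $H$, by Witt's theorem.
Its stabilizer $Q_j$ is a maximal $\theta$-split parabolic subgroup, with Levi subgroup
\[
M_j=\GL(E_j)\times\Sp(V^{(j)}),\qquad V^{(j)}=(E_j\oplus\theta E_j)^\perp .
\]
We have $M_j\cap H=\Sp_{2j}\times H^{(j)}$, where $(\Sp(V^{(j)}),H^{(j)})$ is a smaller pair of defect $t$.
Let $\alpha_j(z)\in G$ act by $z$ on $E_j$, by $z^{-1}$ on $\theta E_j$, and trivially on $V^{(j)}$.

By Kato--Takano \cite{KT1} and Lagier \cite{La}, an invariant functional $\ell$ on $\Pi$ has a
\textbf{constant term} $\ell_j$.
This is the $M_j\cap H$-invariant functional on $\Jac_{Q_j}(\Pi)$ such that, for each $v\in\Pi$ with image $\bar v$,
\[
\ell(\alpha_j(z)v)=\delta_{Q_j}^{1/2}(\alpha_j(z))\,\ell_j(\alpha_j(z)\bar v)\qquad\text{for $|z|$ small}.
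\]
Let $\Exp_j(\ell)$ be the set of $e\in\R$ such that $\ell_j$ is nonzero on a generalized eigenspace
of $\alpha_j$ with eigencharacter of absolute value $|z|^e$.
Put $\Exp(\ell)=\bigcup_j\Exp_j(\ell)$.
It does not change if we pull $\ell$ back along a surjection.
We call $\ell$ \textbf{tempered} if $\Exp(\ell)\subset[0,\infty)$,
and \textbf{discrete} if $\Exp(\ell)\subset(0,\infty)$.

\begin{thm}[{\cite{KT1, KT2}}]\label{KT}
\begin{enumerate}
\item
Constant terms exist for all $\theta$-split parabolic subgroups, and they are transitive.
\item
The coefficients of $\ell$ lie in $L^2(X)$ if and only if $\ell$ is discrete.
They have compact support if and only if $\Exp(\ell)=\emptyset$.
The analogous criteria hold for $\Sp_{2k}\bs\GL_{2k}$ modulo the center.
\end{enumerate}
\end{thm}

The estimates in \cite{KT2} which prove (2) also show that the product of
a coefficient of a tempered functional and a coefficient of a discrete one is integrable on $X$.

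\begin{lem}\label{speh}
Let $e\in\Exp_j(\ell)$, and suppose that $e'/j'>e/j$ for all $j'<j$ and $e'\in\Exp_{j'}(\ell)$.
Let $R$ be a quotient of $\Jac_{Q_j}(\Pi)$ through which $\ell_j$ factors.
Then $R$ has a constituent $S(\delta)|\cdot|^{e/2j}\boxtimes\sigma$
such that $\sigma$ has an invariant functional $\ell'\neq0$ with $e+\Exp(\ell')\subset\Exp(\ell)$.
\end{lem}
\begin{proof}
Map the part of $R$ of exponent $e$ to the functions on $(M_j\cap H)\bs M_j$ by means of $\ell_j$.
Take an irreducible submodule $\lambda\boxtimes\sigma$ of the image.
By Theorem \ref{GL} (1), evaluation at the base point has the form $\ell_\lambda\otimes\ell'\neq0$.
By transitivity, $e+\Exp(\ell')\subset\Exp(\ell)$, and the exponents of $\ell_\lambda$ on the first factor of
$\GL_{2j'}\times\GL_{2j-2j'}$ lie in $\Exp_{j'}(\ell)$.
By the hypothesis and Theorem \ref{KT}, $\lambda|\cdot|^{-e/2j}$ is a discrete series of $\Sp_{2j}\bs\GL_{2j}$.
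Now apply Theorem \ref{GL} (2).
\end{proof}

\subsection{Orbits}
Let $Y\subset V$ be isotropic, with stabilizer $P$.
Put $Y_i=Y\cap V_i$ and $m_i=\dim Y_i$.
The alternating form $\langle y,\theta y'\rangle$ on $Y$ has some rank $2k$,
and its radical $Y_0$ contains $Y_1\oplus Y_2$. Put $l=\dim Y_0-m_1-m_2$.
By Witt's theorem, the \textbf{type} $(m_1,m_2,l,k)$ determines the $H$-orbit of $Y$.
If $l=k=0$, then $Y$ is $\theta$-stable and its orbit is closed.

We view $\tau\rtimes\sigma=\Ind_P^G(\tau\boxtimes\sigma)$ as a space of sections over $P\bs G$,
where $Pg$ corresponds to $g^{-1}Y$.
The support of an invariant functional is then a closed union of orbits.
The geometric lemma for symmetric spaces \cite{O} takes the following form.

\begin{lem}\label{orbit}
Let $\ell$ be an invariant functional on $\tau\rtimes\sigma$, and suppose that the orbit of $Y$ is open in its support.
For $f$ supported in a suitable neighborhood of this orbit,
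\begin{equation}\label{int}
\ell(f)=\int_{P\cap H\bs H}\ell_Y(f(h))\,dh ,
\end{equation}
where $\ell_Y$ is a nonzero functional on $\tau\boxtimes\sigma$ with the following properties.
\begin{enumerate}
\item
It factors through the Jacquet module of $\tau$ for the flag $Y_1\oplus Y_2\subset Y_0\subset Y$,
and through the Jacquet module of $\sigma$ for the image of $\theta Y_0$ in $Y^\perp/Y$.
\item
It is invariant under $\Sp(Y/Y_0)$, and it transforms by a positive character under
$\GL_{m_1}\times\GL_{m_2}\times\GL_l$. Here $\GL_l$ acts diagonally on the two Jacquet modules.
\item
If $l=0$, this character is
\[
\chi(g_1,g_2)=|\det g_1\det g_2|^{1/2}\,|\det g_1/\det g_2|^{t+(m_2-m_1)/2}.
\]
\end{enumerate}
If $Y$ is $\theta$-stable, then $\ell_Y$ is also invariant under the subgroup
$\Sp(Y_1^\perp\cap V_1/Y_1)\times\Sp(Y_2^\perp\cap V_2/Y_2)$, which defines a pair of defect $t-m_1+m_2$.
In this case every nonzero $\ell_Y$ with these properties defines a nonzero invariant functional by \eqref{int}.
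\end{lem}

To check (3), put $m=m_1+m_2+2k$.
On $\GL_{m_i}$, the character $\delta_{P\cap H}$ is $|\det|^{2n_i-m_i+1}$,
the character $\delta_P^{1/2}$ is $|\det|^{(2n-m+1)/2}$,
and normalizing the Jacquet module of $\tau$ contributes $|\det|^k$.
Dividing the first by the other two gives $\chi$.

\begin{lem}\label{closed}
Suppose that $\ell$ is supported on $\theta$-stable subspaces, and that $Y$ lies in its support.
Let $w\in\tau$, and put $\ell'=\ell_Y(w\otimes\cdot)$. Then $\Exp(\ell')\subset\Exp(\ell)$.
\end{lem}
\begin{proof}
Choose a $\theta$-stable Levi subgroup $\GL(Y)\times\Sp(V_0)$ of $P$,
and let $\bar U$ be the opposite unipotent radical.
Take $E_j\subset V_0$, and write $\alpha=\alpha_j(z)$.
Then $\Lie(\bar U)=\mathfrak u_+\oplus\mathfrak u_0\oplus\mathfrak u_-$,
where $\alpha$ acts on the summands by $z$, $1$ and $z^{-1}$.
The involution $\theta$ exchanges $\mathfrak u_\pm$, and $\dim\mathfrak u_+=2jm$ with $m=\dim Y$.

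The $\theta$-stable points of the cell $P\bs P\bar U$ form the orbit of $\bar U\cap H$.
So for $f$ supported in this cell,
\[
\ell(\alpha f)=\int_{\mathfrak u_+}\int_{\mathfrak u_0^\theta}
\ell_Y\bigl(\sigma(\alpha)f(\exp(z^{-1}b+z\theta b+c))\bigr)\,dc\,db .
\]
Replace $b$ by $zb$. Since $f$ is locally constant with compact support on $\bar U$, for small $|z|$ we get
\[
\ell(\alpha f)=|z|^{2jm}\,\ell_Y(\sigma(\alpha)v_f),\qquad v_f=\iint f(\exp(b+c))\,dc\,db .
\]
The vector $v_f$ can be any $w\otimes v$.
Finally, $|z|^{2jm}$ is the ratio of the values of $\delta_{Q_j}^{1/2}(\alpha)$ for $V$ and for $V_0$.
\end{proof}

\subsection{Derivatives of invariant functionals}
The next proposition removes one letter.

\begin{prop}\label{step}
Let $\ell\neq0$ be an invariant functional on $(\rho|\cdot|^x)^\vee\rtimes\sigma$.
Then one of the following holds.
\begin{enumerate}
\item[(a)]
There is an invariant functional $\ell'\neq0$ on $D_{\rho|\cdot|^{x+1}}(\sigma)$, for a pair of defect $t$, such that
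\[
d(2x+1)\in\Exp(\ell),\qquad d(2x+1)+\Exp(\ell')\subset\Exp(\ell).
\]
\item[(b)]
The functional $\ell$ is supported on $\theta$-stable subspaces.
There is an invariant functional $\ell'\neq0$ on $\sigma$, for a pair of defect $t'$,
with $\Exp(\ell')\subset\Exp(\ell)$, and
\[
x=-\tfrac12,\ t'=t;\quad\text{or}\quad\rho|\cdot|^x=|\cdot|^{-t},\ t'=t-1;\quad\text{or}\quad\rho|\cdot|^x=|\cdot|^{t},\ t'=t+1 .
\]
If $\rho|\cdot|^x=|\cdot|^{-t}$ and $t\neq0$, then $\ell$ is given by \eqref{int} with $Y\subset V_1$ and $\ell_Y=\ell'$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\rho'=(\rho|\cdot|^x)^\vee$, and consider an orbit which is open in the support of $\ell$.
Since $\rho'$ is supercuspidal, Lemma \ref{orbit} shows that one of $m_1+m_2$, $l$ and $2k$ equals $d$.
Theorem \ref{GL} (1) excludes $2k=d$.

Suppose first that all such orbits have $m_1+m_2=d$. They are closed, so they make up the support.
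If $d\geq2$, then $m_1=m_2$ by Theorem \ref{GL} (3), and the central character of $\rho'$ gives $x=-1/2$.
If $d=1$, then $\rho'=\chi$, which is $|\cdot|^t$ for $Y\subset V_1$ and $|\cdot|^{-t}$ for $Y\subset V_2$.
Hence (b) follows from Lemma \ref{closed}.

Suppose now that the orbit of type $(0,0,d,0)$ is open in the support, and let $Y$ lie in it.
By Witt's theorem, we can choose $E=E_d$ so that $\theta Y$ is a Lagrangian subspace of $E$
for the form $\langle e,\theta e'\rangle$.
Then $\alpha=\alpha_d(z)$ acts on $Y$ by $z^{-1}$.
Choose a Levi subgroup $M$ of $P$ containing these elements, and let $\bar U$ be the opposite unipotent radical.
The eigenvalues of $\alpha$ on $\Lie(\bar U)$ are among $1$, $z$ and $z^2$.
Hence $\bar U\subset Q_d$, and $PQ_d$ is open.
Let $R\subset\Jac_{Q_d}(\rho'\rtimes\sigma)$ be the image of the sections supported in $PQ_d$.

We claim that $\ell_d|_R\neq0$.
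Let $N$ be the unipotent radical of $Q_d$, and let $\bar Q_d$ be the opposite parabolic subgroup.
By Lemma \ref{orbit}, $\ell_Y$ is invariant under $M\cap N$.
It is an eigenfunctional for the center of $\GL(Y)$ and for the center of the diagonal $\GL_d$,
and hence also for $\alpha$.
Take $v$ with $\ell_Y(v)\neq0$, and a principal congruence subgroup $K$ such that $K\cap M$ fixes $v$.
We choose it to have Iwahori factorizations for $P$ and for $Q_d\cap M$.
Let $C\subset K\cap\bar U$ be a congruence subgroup so small that \eqref{int} holds for sections supported in $PC$,
and that $PC\cap PH\subset P(K\cap H)$.
This is possible since the orbit is locally closed and the orbit map is open.
Let $f$ be the section supported in $PC$ which equals $v$ on $C$.

For $|z|\leq1$, the section $\alpha f$ is supported in $P\alpha C\alpha^{-1}\subset PC$.
Write $h\in K\cap H$ as $g\bar u$ with $g\in K\cap P$ and $\bar u\in K\cap\bar U$.
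Then $f(h\alpha)$ equals $\delta_P^{1/2}(\alpha)\,g\alpha v$ if $\bar u\in\alpha C\alpha^{-1}$, and is zero otherwise.
The Levi component of $g$ lies in $(M\cap N)(K\cap M\cap\bar Q_d)$, and the second factor fixes $\alpha v$.
So $\ell_Y(g\alpha v)=\ell_Y(\alpha v)\neq0$.
By \eqref{int}, $\ell(\alpha f)$ is a positive multiple of $\ell_Y(\alpha v)$ for all $|z|\leq1$.
This proves the claim.

By the geometric lemma, $R$ is induced from $\Jac_{P_d}(\sigma)\boxtimes\rho|\cdot|^x$
along the stabilizer of $\theta Y$ in $\GL(E)$.
Consider the orbits of $\Sp_{2d}$ on the $d$-dimensional subspaces of $E$.
If the form has rank $2k>0$ on such a subspace, its orbit supports no invariant functional.
Indeed, otherwise a Jacquet module of $\rho$ would have an $\Sp_{2k}$-invariant functional,
contrary to cuspidality and Theorem \ref{GL} (1).
So $\ell_d|_R$ is an integral over the Lagrangian Grassmannian of $E$.
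The integrand is a functional on $\Jac_{P_d}(\sigma)\boxtimes\rho|\cdot|^x$
which transforms under $(g,{}^tg^{-1})$ by $|\det g|^{d+1}/|\det g|^{d}=|\det g|$.
Therefore $\ell_d|_R=\ell'\circ\mathrm{pr}$, where
\[
\mathrm{pr}\colon R\twoheadrightarrow D_{\rho|\cdot|^{x+1}}(\sigma)
\]
is $\Sp(V^{(d)})$-equivariant and $\ell'\neq0$ is invariant.
The map $\mathrm{pr}$ transforms under $\alpha$ by the central character of
$\rho|\cdot|^{x+1}\times\rho|\cdot|^x$, whose exponent is $d(2x+1)$.
Now (a) follows from the transitivity of constant terms.
\end{proof}

We apply this along a segment.

\begin{prop}\label{segment}
Let $t\geq0$ and $\Delta=\Delta_\rho[x,y]$ with $x+y<-1$.
Suppose that $\Delta^\vee\rtimes\sigma$ has a discrete invariant functional $\ell\neq0$.
Then $t\geq1$ and $\Delta=|\cdot|^{-t}$,
and $\sigma$ has a nonzero discrete invariant functional for a pair of defect $t-1$.
\end{prop}
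\begin{proof}
For $w=x,x-1,\dots,y$, the representation $\Delta_\rho[w,y]^\vee$ is a quotient of
$(\rho|\cdot|^w)^\vee\times\Delta_\rho[w-1,y]^\vee$.
Since $w+1\neq-y$, formula \eqref{leib} applies to $D_{\rho|\cdot|^{w+1}}$ and $\Delta_\rho[w-1,y]$.
So Proposition \ref{step} turns a nonzero invariant functional on $\Delta_\rho[w,y]^\vee\rtimes\sigma'$
into one on $\Delta_\rho[w-1,y]^\vee\rtimes\sigma''$ for some $\sigma''$.
We apply it to all the letters of $\Delta$ in turn.

Let $A$ be the set of $w$ at which case (a) is used, and let $B$ be the set of $w$ at which the defect changes.
Any other $w$ equals $-1/2$.
Put $b=x-y+1$ and $c=-(x+y+1)>0$. The sum of $2w+1$ over the whole segment is $-bc$, so
\[
\Sigma:=\sum_{w\in A}(2w+1)=-bc-\sum_{w\in B}(2w+1).
\]
If $A\neq\emptyset$, then $d\Sigma\in\Exp(\ell)$ and hence $\Sigma>0$. If $A=\emptyset$, then $\Sigma=0$.

If the absolute value of the defect is $t_0$, it can only rise by one at $w=t_0$,
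or fall by one at $w=-t_0<0$.
As $w$ decreases, $B$ is therefore one of
\[
\emptyset,\qquad\{t\},\qquad\{t,-t-1\},\qquad\{-t\}\ \text{with $t\geq1$}.
\]
In the first three cases $\Sigma\leq-bc<0$, which is impossible.
In the last case, $\rho=\one$, the numbers $b$ and $c$ are positive integers, and $b+c=-2y\geq2t$.
Hence $bc\geq b+c-1\geq2t-1$, and $\Sigma=-bc+2t-1\leq0$.
This forces $A=\emptyset$, so that $\Delta=|\cdot|^{-t}$.
The last assertion is part of Proposition \ref{step} (b).
\end{proof}

\subsection{Siegel exponents of distinguished representations}

\begin{prop}\label{siegel}
If $\Pi$ has a nonzero invariant functional $\ell$, then it has a Siegel exponent which is at most $-(n+t^2)/2$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. We may assume that $t\geq0$.
Choose linearly independent and mutually orthogonal vectors
$v_1,v_3,\dots\in V_1$ and $v_2,v_4,\dots\in V_2$, as part of symplectic bases.
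Let $V^{[m]}=V_1^{[m]}\oplus V_2^{[m]}$ be the orthogonal complement of the first $m$ hyperbolic planes.
The stabilizer of $v_m$ in $\Sp(V^{[m-1]})$ is $J_m=\Sp(V^{[m]})\ltimes N_m$, where $N_m$ is a Heisenberg group.
We identify the characters of $N_m$ with the vectors of $V^{[m]}$.
Put $\Pi_1=\Pi$, and let $\Pi_{m+1}$ be the coinvariants of $\Pi_m$ under $N_m$ and the character $v_{m+1}$.
Then $\Pi_m$ is a smooth representation of $J_m$.
The element $\beta_m(z)$, which scales $v_1,\dots,v_m$ by $z$ and their dual vectors by $z^{-1}$, also acts on it.

Suppose that we have a functional $\ell^{(m)}\neq0$ on $\Pi_m$ which is invariant under $J_m\cap H$
and transforms under $\beta_m(z)$ by $|z|^{c_m}$. We start with $\ell^{(1)}=\ell$ and $c_1=0$.
Let $V_i$ be the summand not containing $v_m$.
The characters of $N_m$ trivial on $N_m\cap H$ form the space $V_i^{[m]}$.
So $\ell^{(m)}$ is a functional on the compactly supported sections of an equivariant sheaf on $V_i^{[m]}$.

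Assume that it is not supported at $0$.
The group $\Sp(V_i^{[m]})\subset H$ acts transitively on the nonzero vectors and preserves Haar measure.
By Frobenius reciprocity, away from $0$ the functional $\ell^{(m)}$ is the integral of
a nonzero $J_{m+1}\cap H$-invariant functional $\ell^{(m+1)}$ on the stalk $\Pi_{m+1}$.
The element $\beta_{m+1}(z)$ is the product of $\beta_m(z)$ and an element of $\Sp(V_i^{[m]})$.
It fixes the character $v_{m+1}$, and it acts on the space of characters $V_i^{[m]}$
with determinant $z^{-\dim V_i^{[m]}}$.
Hence $c_{m+1}=c_m+\dim V_i^{[m]}$. This gives
\[
c_{2k+1}=2k(n-k),\qquad c_{2k}=2k(n-k)-2(n_1-k).
\]

At some stage $m\geq1$, the functional $\ell^{(m)}$ is supported at $0$.
It then factors through $\Jac_{P_m}(\Pi)$.
So this module has a constituent $\mu\boxtimes\sigma$ such that $\sigma$ has a nonzero functional invariant under
$\Sp(V_1^{[m]})\times\Sp(V_2^{[m]})$, and $e(\mu)=c_m-m(2n-m+1)/2$.
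If $m=2k$, then $k\leq n_1$, the new defect is $t$, and $e(\mu)=k-2n_1\leq-k$.
If $m=2k+1$, then $k\leq n_2$, the new defect is $t-1$, and $e(\mu)=k-n\leq-k-t$.
In both cases, the upper bound is the difference between the values of $-(n+t^2)/2$ for $V$ and for $V^{[m]}$.
Now apply the induction hypothesis to $\sigma$.
\end{proof}

\section{The spectrum of $X$}\label{s.main}
From now on, $n_1=a+t$ and $n_2=a$ with $t\geq0$.

\subsection{Statements}

\begin{thm}\label{main}
\begin{enumerate}
\item
For every $\phi\in\Phi(a)$, the space of tempered invariant functionals on $\pi(\phi,t)$ is one-dimensional.
\item
An irreducible representation $\pi$ of $G$ embeds in $L^2(X)$ if and only if
$\pi\cong\pi(\phi,t)$ for a discrete $\phi\in\Phi(a)$.
In this case it occurs with multiplicity one.
\end{enumerate}
\end{thm}

The set $\Phi(a)$ is covered by countably many families
\begin{equation}\label{family}
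\phi=\phi_0\oplus\bigoplus_{i=1}^r\bigl(\phi_i|\cdot|^{s_i}\oplus\phi_i^\vee|\cdot|^{-s_i}\bigr),
\qquad s_i\in\sqrt{-1}\,\R,
\end{equation}
where $\phi_0$ is discrete, and $\phi_1,\dots,\phi_r$ are irreducible and tempered.
Let $\mu$ be a measure in the class defined by Lebesgue measure on each family.

\begin{cor}\label{planch}
As unitary representations of $G$,
\[
L^2(X)\cong\int^\oplus_{\Phi(a)}\pi(\phi,t)\,d\mu(\phi).
\]
In particular, \cite[Conjecture 16.2.2]{SV} holds for $X$.
\end{cor}
\begin{proof}
By the Plancherel theorem for $p$-adic symmetric spaces (\cite{D}; see also \cite[Theorem 7.3.1]{SV}),
$L^2(X)$ is quasi-equivalent to the sum of the representations
$\Ind_Q^G L^2(M\cap H\bs M)_{\mathrm{disc}}$.
Here $Q$ runs over the standard $\theta$-split parabolic subgroups, $M$ is the $\theta$-stable Levi subgroup,
and the discrete part is taken modulo the center.
The space $M\cap H\bs M$ is a product of spaces $\Sp_{2k}\bs\GL_{2k}$ and a space like $X$ of defect $t$.
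By Theorems \ref{GL} (2) and \ref{main} (2), the sum is therefore made of the direct integrals,
over the families \eqref{family}, of
\[
I=S(\delta_1)\times\dots\times S(\delta_r)\rtimes\pi(\phi_0,t).
\]
Here $\delta_i$ has parameter $\phi_i|\cdot|^{s_i}$.

For almost all $(s_i)$, we may use intertwining isomorphisms to replace the factor $\delta_i|\cdot|^{1/2}$
in $S(\delta_i)\subset\delta_i|\cdot|^{-1/2}\times\delta_i|\cdot|^{1/2}$ by $\delta_i^\vee|\cdot|^{-1/2}$,
and to reorder the factors.
This embeds $I$ into the dual of a standard module, whose socle is $\pi(\phi,t)$.
Since $I$ is unitary, it follows that $I\cong\pi(\phi,t)$;
this argument is taken from the proof of \cite[Proposition 3.13]{At}.
It remains to find the multiplicity.
By \cite{Be}, it is almost everywhere bounded by the dimension of the space of tempered invariant functionals.
This dimension is one by Theorem \ref{main} (1).
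\end{proof}

\begin{cor}\label{cusp}
If $\phi$ is discrete and trivial on $\SL_2(\C)$, then $\pi(\phi,t)$ embeds in $C_c^\infty(X)$.
\end{cor}
\begin{proof}
Let $\ell\neq0$ be the discrete invariant functional on $\pi=\pi(\phi,t)$.
Suppose that $\Exp_j(\ell)\neq\emptyset$, with $j$ minimal.
By Lemma \ref{speh}, a Jacquet module of $\pi$ has a constituent $S(\delta)|\cdot|^s\boxtimes\sigma$ with $s>0$.
So $\Jac_{\rho|\cdot|^x}(\pi)\neq0$ for some letter with $x>-1/2$.
Lemma \ref{xu} for $\psi(\phi,t)$ leaves only the possibility $t=0$, $\rho=\one$ and $x=0$.
But this letter is not in the supercuspidal support of $\pi$.
Now apply Theorem \ref{KT} (2).
\end{proof}

\subsection{Examples}
We write $\Delta=\Delta_\one[0,-1]$.

First, let $a=1$.
The discrete series of $\Sp_{2t+2}\times\Sp_2\bs\Sp_{2t+4}$ are the representations
$L(|\cdot|^{-t},\dots,|\cdot|^{-1},\delta|\cdot|^{-1/2};\one)$,
where $\delta$ runs over the discrete series of $\mathrm{PGL}_2(F)$.

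Next, let $t=1$ and $\phi=S_2$, so that $\pi(\phi,1)=L(|\cdot|^{-1},\Delta;\one)$.
Its Jacquet module along $Q_1$ has the constituent $|\det|^{-1/2}\boxtimes\one_{\Sp_2}$,
which is distinguished and has negative exponent.
Nevertheless, $\pi(\phi,1)$ is a discrete series.
So Theorem \ref{main} cannot be read off from the Jacquet modules alone.

Finally, let $t=0$ and $\phi=S_2\oplus S_2$.
By \cite[Proposition 3.13]{At}, the packet $\Pi_{\psi(\phi,0)}$ contains $L(\Delta;T)$,
where $T$ is the generic tempered representation of $\Sp_4$ with parameter $S_1\oplus S_1\oplus S_3$.
Its Siegel exponents are at least $-1$, so it has no invariant functional by Proposition \ref{siegel}.
The member $\pi(\phi,0)=L(\Delta,\Delta;\one)$ has a tempered invariant functional, which is not discrete.

\section{Proof of Theorem \ref{main}}\label{s.proof}

\subsection{The invariant functional on $\pi(\phi,t)$}
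We begin with the case $t=0$ (compare \cite{GRS, LM}).

\begin{lem}\label{t=0}
Let $t=0$, and let $\tau$ be an irreducible tempered representation of $\GL_{2a}$.
Then \eqref{int}, for a $\theta$-stable Lagrangian $Y$, identifies
the $\GL_a\times\GL_a$-invariant functionals on $\tau$
with the invariant functionals on $\tau|\cdot|^{1/2}\rtimes\one$.
\end{lem}
\begin{proof}
A Lagrangian has type $(a-k,a-k,0,k)$. Suppose that its orbit is open in the support of an invariant functional.
By Lemma \ref{orbit}, the Jacquet module of $\tau$ of type $(2a-2k,2k)$ has a constituent $\mu_1\boxtimes\mu_2$
such that $e(\mu_1)=0$ and $\mu_2$ has an $\Sp_{2k}$-invariant functional.
Write $\tau$ as a product of unitary discrete series.
Since $e(\mu_1)=0$, each factor goes entirely into $\mu_1$ or entirely into $\mu_2$.
So $\mu_2$ is generic, and $k=0$ by Theorem \ref{GL} (1).
\end{proof}

Let $\phi\in\Phi(a)$.
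By Theorem \ref{GL} (4) and Lemma \ref{t=0}, the representation $J(\phi,0)$ has a nonzero invariant functional,
unique up to a scalar.
For a subspace $Y\subset V_1$ of dimension $t$, the character $\chi$ of Lemma \ref{orbit} is $Z_t^\vee$.
So \eqref{int} gives an invariant functional $\ell_\phi\neq0$ on $J(\phi,t)=Z_t^\vee\rtimes J(\phi,0)$.
It is supported on the $\theta$-stable Lagrangians.
By Lemma \ref{low} (2) and Proposition \ref{siegel}, it vanishes on the kernel of $J(\phi,t)\to\pi(\phi,t)$.
Hence it is an invariant functional on $\pi(\phi,t)$.

\begin{lem}\label{pq}
The constant term $(\ell_\phi)_j$ factors through a quotient of $\Jac_{Q_j}(J(\phi,t))$
which consists of the $(p,q)$-pieces with $q\leq j$.
\end{lem}
\begin{proof}
Let $f$ be a section whose support $S$ lies in the open set $\{Y\mid\dim(Y\cap E_j)<j\}$.
The support of $\alpha_j(z)f$ is $\alpha_j(z)S$.
It suffices to show that this set contains no $\theta$-stable Lagrangian when $|z|$ is small.

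Otherwise, by compactness, there are $z_i\to0$ and $Y^{(i)}\to Y\in S$ such that
the Lagrangians $\alpha_j(z_i)Y^{(i)}$ are $\theta$-stable and converge to some $Y^{(\infty)}$.
Since $z_i\alpha_j(z_i)$ tends to the projection onto $\theta E_j$,
the space $Y^{(\infty)}$ contains the projection of $Y$.
This projection has dimension $2j-\dim(Y\cap E_j)>j$.
As $Y^{(\infty)}$ is $\theta$-stable, it meets both $E_j$ and $\theta E_j$ in dimension greater than $j$.
These two intersections are orthogonal, which contradicts the perfect duality between $E_j$ and $\theta E_j$.
\end{proof}

\begin{lem}\label{word}
Suppose that the $(p,q)$-piece of $\Jac_{Q_j}(J(\phi,t))$ has a constituent
$S(\delta)|\cdot|^s\boxtimes\sigma$ with $s<0$. Then $t\geq1$ and $q>j$.
\end{lem}
\begin{proof}
Write $\delta|\cdot|^{s-1/2}=\Delta_\rho[x,y]$, so that $x+y<-1$.
Then $S(\delta)|\cdot|^s$ has the word
\[
(x,x-1,\dots,y,\ x+1,x,\dots,y+1).
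\]
By \eqref{piece}, this word is a shuffle of beginnings of the words of the factors of
$\lambda(\phi,t)$ and $\lambda(\phi,t)^\vee$.
Those coming from $\lambda(\phi,t)$ have total degree $q$. They are
\begin{itemize}
\item
decreasing runs $(u,\dots,w)$ with $u+w\geq-1$, and a beginning of $(-t,\dots,-1)$.
\end{itemize}
Those coming from $\lambda(\phi,t)^\vee$ are
\begin{itemize}
\item
decreasing runs $(u,\dots,w)$ with $u+w\geq1$, and a beginning of $(1,\dots,t)$.
\end{itemize}

Consider the last letter $y$ of the first half.
It cannot belong to a decreasing run, since the run would start at some $u\leq x$, and $u+y<-1$.
As $y<0$, it comes from $(-t,\dots,-1)$.
The first half is decreasing, so it is the first letter of this word.
Thus $t\geq1$, $\rho=\one$, $y=-t$ and $x\leq t-2$.

If $x>y$, the preceding letter $1-t\leq0$ belongs to a decreasing run starting at some $u\leq x\leq t-2$.
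Then $u+1-t\leq-1$. So this run comes from $\lambda(\phi,t)$, and $u=x$.
In any case, all $j$ letters of the first half come from $\lambda(\phi,t)$.
The last letter of the whole word is $1-t\leq0$.
A decreasing run containing it starts at some $u\leq x+1\leq t-1$, so that $u+1-t<1$.
Hence this letter also comes from $\lambda(\phi,t)$, and $q>j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Suppose that $\Exp_j(\ell_\phi)$ contains a negative number, with $j$ minimal.
By Lemmas \ref{speh} and \ref{pq}, a piece with $q\leq j$ has a constituent
$S(\delta)|\cdot|^s\boxtimes\sigma$ with $s<0$.
This contradicts Lemma \ref{word}. So $\ell_\phi$ is tempered.

Conversely, let $\ell$ be a tempered invariant functional on $\pi(\phi,t)$, and pull it back to
$|\cdot|^t\times\dots\times|\cdot|^1\rtimes J(\phi,0)$.
If $t\geq1$, apply Proposition \ref{step} to the letter $|\cdot|^{-t}$.
Case (a) would give the exponent $1-2t<0$.
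So $\ell$ comes by \eqref{int} from a tempered invariant functional on
$|\cdot|^{t-1}\times\dots\times|\cdot|^1\rtimes J(\phi,0)$.
Continuing in this way, we see that $\ell$ comes from an invariant functional on $J(\phi,0)$.
These form a one-dimensional space.
\end{proof}

\subsection{The only if part of (2)}\label{only}
Let $\pi$ be irreducible with a discrete invariant functional $\ell\neq0$.
Pull $\ell$ back to the standard module \eqref{std} of $\pi$.
We apply Proposition \ref{segment} successively to the factors with $x_i+y_i<-1$.
They must be
\[
\Delta_1=|\cdot|^{-t},\quad\Delta_2=|\cdot|^{1-t},\quad\dots,\quad\Delta_r=|\cdot|^{r-1-t}
\qquad\text{with $0\leq r\leq t$}.
\]
We also obtain a nonzero discrete invariant functional on
$I=\Delta_{r+1}^\vee\times\dots\times\Delta_s^\vee\rtimes T$, for a pair of defect $t-r$.

The remaining factors satisfy $x_i+y_i\geq-1$.
By Lemma \ref{low} (1) and Proposition \ref{siegel},
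\[
-\frac{n-r}{2}\ \leq\ \sum_{i>r}e(\Delta_i)\ \leq\ -\frac{n-r+(t-r)^2}{2}.
\]
Hence $r=t$, and equality holds.
This means that $x_i+y_i=-1$ for all $i>t$, and that $T$ is a representation of the trivial group.
So $I=\tau|\cdot|^{1/2}\rtimes\one$ with $\tau$ irreducible and tempered.
By Lemma \ref{t=0} and Theorem \ref{GL} (4), $\tau=\tau_\phi$ for some $\phi\in\Phi(a)$.
Therefore $\pi\cong\pi(\phi,t)$, and the invariant functional on $I=J(\phi,0)$ is discrete.
The next lemma completes the argument.

\begin{lem}
If the invariant functional on $J(\phi,0)$ is discrete, then $\phi$ is discrete.
\end{lem}
\begin{proof}
Suppose not. Then $\tau_\phi=\delta\times\tau_{\phi'}\times\delta^\vee$
for a unitary discrete series $\delta$ and a symplectic parameter $\phi'$.
For $u\in\C$, put
\[
\tau_u=\delta|\cdot|^u\times\tau_{\phi'}\times\delta^\vee|\cdot|^{-u},\qquad I_u=\tau_u|\cdot|^{1/2}\rtimes\one .
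\]
By \cite{BD}, the open orbit gives a nonzero meromorphic family of
$\GL_a\times\GL_a$-invariant functionals on $\tau_u$.
After multiplying by a power of $u$, it is holomorphic and nonzero at $u=0$.
By \eqref{int}, we get a holomorphic family of invariant functionals $\ell_u$ on $I_u$.
Here $\ell_0\neq0$ is discrete, by the hypothesis and Lemma \ref{t=0}.

Fix a vector in the compact picture whose coefficient $F_u=\sum_{i\geq0}u^iF^{(i)}$ satisfies $F_0\neq0$.
Each $F^{(i)}$ is a coefficient of an invariant functional on the representation $I_u\bmod u^{i+1}$,
whose constituents are those of $J(\phi,0)$.
By Lemmas \ref{speh} and \ref{word}, every invariant functional on such a representation is tempered.
So the inner product $\langle F^{(i)},F_0\rangle$ on $X$ converges absolutely.

The infinitesimal character of $I_u$ is not constant.
So some element $\zeta$ of the Bernstein center acts on $I_u$ by a scalar
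$cu^i+O(u^{i+1})$ with $c\neq0$ and $i\geq1$.
Comparing Taylor coefficients, we get $\zeta F^{(i)}=cF_0$.
On the other hand, $\zeta$ kills the unitary representation generated by $F_0$, and hence so does its adjoint $\zeta^*$.
On the vectors fixed by a compact open subgroup, both act through the Hecke algebra. Therefore
\[
c\,\langle F_0,F_0\rangle=\langle\zeta F^{(i)},F_0\rangle=\langle F^{(i)},\zeta^*F_0\rangle=0 .
\]
This is a contradiction.
\end{proof}

\subsection{The if part of (2)}

\begin{lem}\label{supp}
Let $\pi$ be irreducible with a tempered invariant functional $\ell\neq0$.
Then $\pi$ has the same supercuspidal support as $\pi(\phi,t)$ for some $\phi\in\Phi(a)$.
If $\ell$ is not discrete, we can choose $\phi$ to be non-discrete.
\end{lem}
\begin{proof}
We use induction on $a$. If $\ell$ is discrete, the assertion follows from \S\ref{only}.
Otherwise, take $j$ minimal with $0\in\Exp_j(\ell)$.
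By Lemma \ref{speh}, $\Jac_{Q_j}(\pi)$ has a constituent $S(\delta)\boxtimes\sigma$
such that $\sigma$ has a nonzero tempered invariant functional.
By induction, $\sigma$ has the supercuspidal support of some $\pi(\phi',t)$.
Then $\pi$ has that of $\pi(\phi'\oplus\phi_\delta\oplus\phi_\delta^\vee,t)$,
where $\phi_\delta$ is the parameter of $\delta$.
\end{proof}

The supercuspidal support of $\pi(\phi,t)$ determines $\phi$.
Indeed, let $\mathcal{S}$ be the supercuspidal support of $\tau_\phi$.
The letters of $\pi(\phi,t)$, together with their contragredients, form the multiset
\[
\{|\cdot|^{\pm1},\dots,|\cdot|^{\pm t}\}+\mathcal{S}|\cdot|^{1/2}+\mathcal{S}|\cdot|^{-1/2}.
\]
This determines $\mathcal{S}$, and $\mathcal{S}$ determines the tempered representation $\tau_\phi$.

Now let $\phi$ be discrete.
The functional $\ell_\phi$ is tempered, so it is discrete by Lemma \ref{supp}.
Hence $\pi(\phi,t)$ embeds in $L^2(X)$ by Theorem \ref{KT}.
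The multiplicity is one by Theorem \ref{main} (1).
This finishes the proof of Theorem \ref{main}. \qed

\end{document}
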